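\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\theoremstyle{definition}
\newtheorem{definition}{Definition}

\def\R{\mathbb{R}}
\def\E{\mathbb{E}}
\def\P{\mathbb{P}}
\def\cP{\mathcal{P}}
\def\cA{\mathcal{A}}
\def\cF{\mathcal{F}}
\def\Id{\mathrm{Id}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\spn}{span}

\begin{document}

\title{Upper-bounding the width of phase transitions without convexity}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\centerline{{\bf Abstract}} \vspace*{0.1in}

For Gaussian under-determined linear systems, $\ell_1$-optimization passes from failure to success at a sharp threshold. The general theory of this phenomenon rests on convexity. We prove that convexity is not needed: \emph{every} monotone property of a random subspace of $\R^n$ has a sharp threshold. If the property appears near dimension $m_*$, the transition has width $O(\sqrt{\min(m_*,n+1-m_*)})$, with exponentially small tails on both sides. We also find the best constant. The variance of the transition point is at most $(2+o(1))m_*(n-m_*)/n$, and circular cones attain this value. The results apply to recovery of any set of signals with any penalty function. The bound $O(\sqrt{m_*})$ on the width extends to Gaussian systems of inequalities over an arbitrary set. In particular, the capacity of the Ising perceptron has fluctuations $O(\sqrt n)$.

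\vspace*{0.25in} \noindent {\bf Index Terms: Linear systems of equations; compressed sensing; sharp thresholds; random subspaces; perceptrons}.

\section{Introduction}
\label{sec:intro}

The problem behind this paper is the recovery of an unknown $x\in\R^n$ from the $m$ equations
\begin{equation}
Ax=y, \label{eq:system}
\end{equation}
where $A$ is an $m\times n$ matrix with i.i.d.\ standard normal entries. The unknown belongs to a set $X$ of structured vectors, and it is estimated by solving
\begin{equation}
\min_z\ f(z)\quad\mbox{subject to}\quad Az=y. \label{eq:opt}
\end{equation}
The standard example has $f(z)=\|z\|_1$ and sparse $x$. In the \emph{linear regime} $m=\alpha n$, we call a probability \emph{overwhelming} if it is within $e^{-\Omega(n)}$ of one.

Different choices of $X$ give different thresholds. The \emph{weak} threshold concerns the $k$-sparse vectors with one support and one sign pattern. The \emph{sectional} threshold concerns one support and all signs, and the \emph{strong} threshold concerns all $k$-sparse vectors.

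Donoho \cite{Donoho} computed the weak threshold of $\ell_1$-optimization by counting faces of projected cross-polytopes; see also \cite{DT}. Stojnic \cite{Sto09} derived the same curve as a sufficient condition from Gordon's escape theorem \cite{Gordon}. In \cite{Sto13} he combined Gordon's comparison with convex duality to show that beyond this curve recovery fails with overwhelming probability. That argument grew into the convex Gaussian min-max theorem \cite{TOH}. Amelunxen, Lotz, McCoy and Tropp \cite{ALMT} gave a general explanation. For every closed convex cone, the probability that $\ker A$ meets the cone nontrivially drops from near one to near zero in a window of width $O(\sqrt{\min(\delta,n-\delta)})$ around its statistical dimension $\delta$. Refinements appear in \cite{MT,GNP}, and extensions to other matrices in \cite{OT,Chen}.

These converse results require the set of directions that spoil recovery to be convex. It is not convex for the strong and sectional thresholds, nor in general for a nonconvex $f$. For such sets Gordon's theorem still gives a sufficient condition, but it does not say whether there is a sharp transition. Gaussian concentration does not settle this either. It determines $\min_w\|Aw\|_2$ over a set of unit vectors up to $O(1)$, which cannot separate a zero minimum from a small positive one.

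We show that a sharp transition always exists. Add Gaussian rows one at a time, and let $M$ be the number of rows at which a given monotone property first holds. Monotone properties are defined in Section \ref{sec:key}. They include the success of (\ref{eq:opt}) for arbitrary $f$ and $X$. Theorem \ref{thm:main} states that for an absolute constant $c>0$ and all $m,t$,
\begin{equation}
\P(M\le m)\;\P(M\ge m+t)\ \le\ \exp\Big(-\frac{c\,t^2}{m+t}\Big). \label{eq:intro1}
\end{equation}
For properties of the row space this gives the window of \cite{ALMT} without convexity. For these properties Theorem \ref{thm:sharp} also gives the optimal constant. If $m_*$ is a median of $M$ and $\min(m_*,n-m_*)\to\infty$, then
\begin{equation}
\Var M\ \le\ (2+o(1))\,\frac{m_*(n-m_*)}{n}, \label{eq:intro2}
\end{equation}
with equality for circular cones. Our theorems do not give a formula for $m_*$, which depends on the problem.

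The closest general results that we know concern other settings. Friedgut and Kalai \cite{FK} and Friedgut \cite{Friedgut} treat monotone properties of the discrete cube, where sharp thresholds need further hypotheses. Rossman \cite{Rossman} treats subspaces over a fixed finite field. For the Ising perceptron, Xu \cite{Xu} and Nakajima and Sun \cite{NS} proved that the transition has width $o(n)$; they also cover non-Gaussian constraints, which we do not. Altschuler \cite{Alt} proved concentration of the \emph{margin} for feasibility problems over arbitrary sets, with the number of constraints held fixed. To our knowledge (\ref{eq:intro1}) and (\ref{eq:intro2}) are new.

Several ideas in the proofs are borrowed. Lemma \ref{lem:half} adapts the fragmentation argument of \cite{ALWZ,FKNP}. The induction in Section \ref{sec:general} follows the pattern of Talagrand \cite{Tal} and Maurey \cite{Maurey}. Section \ref{sec:subspace} uses the Gaussian isoperimetric function along a martingale, as in \cite{BL,BM}, and the rotation trick behind the Kac--Bernstein characterization of the normal law. The central limit argument in Lemma \ref{lem:haar} is that of Meckes \cite{Meckes09}.

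Section \ref{sec:key} defines monotone properties and lists the classical tools. Section \ref{sec:general} proves (\ref{eq:intro1}). Section \ref{sec:subspace} specializes to subspaces and proves (\ref{eq:intro2}). Section \ref{sec:discuss} discusses the results.

\section{Key theorems}
\label{sec:key}

Throughout, $g_1,g_2,\dots$ are independent standard normal vectors in $\R^n$, and $\gamma$ is their law. The matrix $A_m$ has rows $g_1,\dots,g_m$, and $V_m$ is its row space. The letters $C,c$ denote positive absolute constants that may change from line to line. All sets are assumed universally measurable. This covers Borel sets, analytic sets and their complements.

\begin{definition}
A \emph{merging matrix} is a matrix $\Theta$ with nonnegative entries and orthonormal rows. A set $\cP$ of matrices with $n$ columns and any number of rows is a \emph{monotone property} if, for all merging matrices $\Theta$,
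\[
\Theta A\in\cP\quad\Longrightarrow\quad A\in\cP .
\]
It is a \emph{subspace property} if $\cP=\{A:\mbox{the row space of }A\mbox{ belongs to }\cA\}$, where $\cA$ is a family of subspaces that is closed under enlargement, contains $\R^n$, and does not contain $\{0\}$.
\end{definition}

Deleting rows is multiplication by a merging matrix, so a monotone property survives the addition of rows. Every subspace property is monotone. We write
\[
M=\min\{m\ge0: A_m\in\cP\},\qquad p_m=\P(A_m\in\cP)=\P(M\le m),
\]
and we always assume that $p_m>0$ for some $m$. An integer median of $M$ is denoted by $m_*$.

The first theorem is an elementary null-space characterization. It shows that the problems of interest fit this definition.

\begin{theorem}[Examples of monotone properties]
\label{thm:examples}
Let $f:\R^n\to\R$ be a Borel function and let $X,S\subset\R^n$ be Borel sets. The following properties of $A$ are monotone.
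\begin{enumerate}
\item Every $x\in X$ is the unique solution of (\ref{eq:opt}) with $y=Ax$.
\item No $w\in S$ satisfies $Aw=0$.
\item No $w\in S$ satisfies $(Aw)_i\ge\kappa$ for all $i$, where $\kappa\ge0$ is fixed.
\item Every $w\in S$ satisfies $\|Aw\|_2>f(w)$.
\end{enumerate}
The first two depend only on the row space of $A$.
\end{theorem}
\begin{proof}
Property 1 holds exactly when $\ker A$ misses the analytic set $\{z-x: x\in X,\ z\ne x,\ f(z)\le f(x)\}$. So 1 and 2 follow from $\ker A\subset\ker\Theta A$. The rows of $\Theta$ are nonnegative and have sums at least one, which gives 3. Finally $\|\Theta Aw\|_2\le\|Aw\|_2$ gives 4.
\end{proof}

The only outside result needed in Section \ref{sec:general} is Gaussian hypercontractivity.

\begin{theorem}[\cite{Nelson}; see also \cite{OD}]
\label{thm:hyper}
Let $x,y$ be jointly Gaussian, each with law $\gamma$, with $\E xy^T=\rho\,\Id$. If $a,b\ge0$ and $ab\ge\rho^2$, then
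\[
\P(x\in U',\ y\in U)\le\gamma(U')^{1/(1+a)}\,\gamma(U)^{1/(1+b)} .
\]
Also, $\|q\|_{L^3(\gamma)}\le2\|q\|_{L^2(\gamma)}$ for every polynomial $q$ of degree at most two.
\end{theorem}

Section \ref{sec:subspace} needs two more standard facts.

\begin{theorem}
\label{thm:standard}
\begin{enumerate}
\item {\rm(Poincar\'e inequality; see \cite{MeckesBook}.)} If $N\ge3$ and $h:SO(N)\to\R$ is $1$-Lipschitz in the Frobenius norm, then $\Var h\le C/N$ under Haar measure.
\item {\rm(Stein's bound; see \cite{NP}.)} Let $T,\Gamma$ be bounded random variables with $\E[T\psi(T)]=\E[\Gamma\psi'(T)]$ for all $\psi\in C^1(\R)$. If $Z$ is standard normal and $h$ is $1$-Lipschitz, then $|\E h(T)-\E h(Z)|\le\E|\Gamma-1|$.
\end{enumerate}
\end{theorem}

\section{Upper-bounding the width -- general monotone properties}
\label{sec:general}

Suppose that $p_m$ is positive but small. We will build $m$ rows that have the property, one at a time, out of the stream $g_1,g_2,\dots$. Usually we take the next vector as it is. Occasionally we spend several vectors and combine them into a more useful row. Monotonicity then passes the property to the part of the stream that was used.

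A \emph{blend} of $z_1,\dots,z_r$ is a vector $\sum_i\theta_iz_i$ with $\theta_i\ge0$, $\sum_i\theta_i^2=1$, and all $\theta_i^2$ rational. A blend of blends of disjoint groups is again a blend. There are countably many choices of coefficients, so blends can be selected measurably.

Plain sampling takes $1/\gamma(U)$ vectors to hit a set $U$. Our first goal is to show that blending takes only $O(\log(e/\gamma(U)))$. The next lemma halves the logarithm.

\begin{lemma}
\label{lem:half}
There is an absolute integer $L$ with the following property. Let $K\ge5$ be an integer and let $\gamma(U)\ge e^{-K}$. Let $\mathcal Z$ be a list of $LK$ independent standard normal vectors, and put
\[
U'=\{x:\ \mbox{some blend of $x$ and the vectors of $\mathcal Z$ lies in }U\}.
\]
Then $\P(\gamma(U')<e^{-K/2})\le2e^{-2K}$.
\end{lemma}
\begin{proof}
Let $\epsilon=1/100$. Index $\mathcal Z$ as $z_{k,l}$ with $1\le k\le K$ and $1\le l\le L$. Add independent standard normal vectors $z_{1,0},\dots,z_{K,0}$. For $\tau\in\{0,\dots,L\}^K$ put
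\[
y_\tau=K^{-1/2}\sum_{k=1}^Kz_{k,\tau_k}.
\]
Call $\tau$ \emph{good} if $y_\tau\in U$. Call it \emph{isolated} if it is good and agrees with every good $\tau'$ in more than $\epsilon K$ places.

If one isolated $\tau$ exists, every isolated sequence agrees with it in more than $\epsilon K$ places. The fraction of isolated sequences is therefore always at most $2^KL^{-\epsilon K}$. Choose $L$ so that this is at most $e^{-3K}$. By symmetry all sequences are equally likely to be isolated, so the zero sequence is isolated with probability at most $e^{-3K}$. For $\mathbb Q=\P(\,\cdot\mid y_0\in U)$ this gives
\begin{equation}
\mathbb Q(0\mbox{ is isolated})\le e^{-2K}. \label{eq:isolated}
\end{equation}
Under $\mathbb Q$ the list $\mathcal Z$ keeps its law and remains independent of the $z_{k,0}$.

Now fix $\mathcal Z$ with $\gamma(U')<e^{-K/2}$. Suppose that $0$ is good but not isolated. Then there is a good $\tau$ for which $S=\{k:\tau_k=0\}$ has at most $\epsilon K$ elements. The set $S$ is nonempty, since otherwise $U'=\R^n$. The vector $y_\tau$ is a blend of $\mathcal Z$ and
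\[
x_S=|S|^{-1/2}\sum_{k\in S}z_{k,0},
\]
so $x_S\in U'$.

For a fixed $S$, the vectors $x_S$ and $y_0$ have correlation at most $\sqrt\epsilon$ under $\P$. Theorem \ref{thm:hyper} with $a=1$ and $b=\epsilon$ gives
\[
\mathbb Q(x_S\in U'\mid\mathcal Z)\le\gamma(U')^{1/2}\gamma(U)^{-\epsilon/(1+\epsilon)}\le e^{-0.24K}.
\]
There are at most $(e/\epsilon)^{\epsilon K}\le e^{0.06K}$ choices of $S$. Hence, given this $\mathcal Z$, the sequence $0$ is isolated with $\mathbb Q$-probability at least $1-e^{-0.18K}\ge1/2$. Comparison with (\ref{eq:isolated}) finishes the proof.
\end{proof}

\begin{lemma}
\label{lem:hit}
Let $\gamma(U)>0$, and let $R_U$ be the least $r$ such that some blend of $g_1,\dots,g_r$ lies in $U$. There are absolute constants $C_1,\lambda_1>0$ such that
\[
\E e^{\lambda R_U}\le\big(e/\gamma(U)\big)^{C_1\lambda}\qquad(0<\lambda\le\lambda_1).
\]
\end{lemma}
\begin{proof}
It suffices to show, by induction on the integer $K\ge1$, that $\gamma(U)\ge e^{-K}$ implies $\E e^{\lambda R_U}\le e^{C_1\lambda K}$. For $K\le4$, each $g_i$ lies in $U$ with probability at least $e^{-4}$. So the claim holds if $C_1$ is large and $\lambda_1$ is small. We also require $C_1\ge5L$ and $\lambda_1\le1/L$.

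Let $K\ge5$. Draw batches of $LK$ vectors until one of them has $\gamma(U')\ge e^{-K/2}$, and let $\nu$ be the number of batches. Lemma \ref{lem:half} gives $\P(\nu>j)\le(2e^{-2K})^j$. With $s=\lambda LK\le K$,
\[
\E e^{s(\nu-1)}=1+(1-e^{-s})\sum_{j\ge1}e^{sj}\,\P(\nu>j)\le1+s\sum_{j\ge1}(2e^{-K})^j\le e^s .
\]
After the last batch it is enough to hit its set $U'$ with a blend of the later vectors. These are independent of $U'$, and $\lceil K/2\rceil\le3K/5$. The induction hypothesis therefore gives
\[
\E e^{\lambda R_U}\le e^{2\lambda LK}e^{3C_1\lambda K/5}\le e^{C_1\lambda K}. \qedhere
\]
\end{proof}

We next decide when extra vectors are worth spending. Below, $u(x)$ stands for the chance of eventual success if the next row is $x$. The important feature of the bound is that its exponent is quadratic in $\lambda$.

\begin{lemma}
\label{lem:step}
There are absolute constants $C_0,\lambda_0>0$ with the following property. Let $0<\lambda\le\lambda_0$, and let $u:\R^n\to[0,1]$ satisfy $\E u(g_1)>0$. Then there are a stopping time $R\ge1$ and a blend $x$ of $g_1,\dots,g_R$, determined by these vectors, such that
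\[
\E\,\frac{e^{\lambda(R-1)}}{u(x)}\le\frac{e^{C_0\lambda^2}}{\E u(g_1)} .
\]
\end{lemma}
\begin{proof}
Take $\lambda_0=\min(\lambda_1,1/(2C_1))$, so that $\mu=C_1\lambda\le1/2$. Put
\[
b=\max_{0\le t\le1}\ t\,\big(\gamma(u\ge t)/e\big)^{\mu}>0 .
\]
The maximum is attained at some $t_0$, by upper semicontinuity.

If $u(g_1)\ge b$, take $R=1$ and $x=g_1$. Otherwise draw $g_2,g_3,\dots$ until some blend $x$ of these vectors has $u(x)\ge t_0$. In the second case, Lemma \ref{lem:hit} bounds the conditional mean of $e^{\lambda(R-1)}/u(x)$ by $1/b$. Write $\max(u(g_1),b)=be^\zeta$ with $\zeta\ge0$. Then
\[
\E u(g_1)\cdot\E\,\frac{e^{\lambda(R-1)}}{u(x)}\le\E e^{\zeta}\;\E e^{-\zeta}\le\exp\big(\E\zeta^2e^\zeta\big),
\]
where we used $e^{\pm\zeta}\le1\pm\zeta+\zeta^2e^\zeta/2$. The definition of $b$ gives $\P(\zeta\ge s)\le e^{1-s/\mu}$ for $s>0$. Hence
\[
\E\zeta^2e^\zeta\le e\int_0^\infty(2s+s^2)e^{-s/(2\mu)}\,ds\le16e\mu^2 . \qedhere
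\]
\end{proof}

We now chain $m$ such steps. For a fixed finite list of rows $Y$, let
\[
p_m(Y)=\P\big((Y,g_1,\dots,g_m)\in\cP\big),\qquad M(Y)=\min\{r\ge0:(Y,g_1,\dots,g_r)\in\cP\}.
\]
We claim that for all $Y$ and $m$ with $p_m(Y)>0$, and all $0<\lambda\le\lambda_0$,
\begin{equation}
\E e^{\lambda(M(Y)-m)}\le\frac{e^{C_0\lambda^2m}}{p_m(Y)} . \label{eq:induction}
\end{equation}
For $m=0$ we have $Y\in\cP$, and both sides equal one.

For $m\ge1$, apply Lemma \ref{lem:step} to $u(x)=p_{m-1}(Y,x)$, whose mean is $p_m(Y)$. The matrix with rows $(Y,x,g_{R+1},\dots,g_{R+r})$ is a merging matrix times the matrix with rows $(Y,g_1,\dots,g_{R+r})$. Therefore $M(Y)\le R+M'$, where $M'$ is $M(Y,x)$ computed from the fresh vectors $g_{R+1},g_{R+2},\dots$. Conditioning on $g_1,\dots,g_R$ and using (\ref{eq:induction}) for $m-1$, we obtain
\[
\E e^{\lambda(M(Y)-m)}\le e^{C_0\lambda^2(m-1)}\,\E\,\frac{e^{\lambda(R-1)}}{u(x)}\le\frac{e^{C_0\lambda^2m}}{p_m(Y)} .
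\]
This proves (\ref{eq:induction}), and leads to the main theorem.

\begin{theorem}[Every monotone property has a sharp threshold]
\label{thm:main}
There is an absolute constant $c>0$ such that the following holds for every $n$, every monotone property, every integer $m\ge0$ and every $t>0$.
\begin{enumerate}
\item $\displaystyle\P(M\le m)\,\P(M\ge m+t)\le\exp\Big(-\frac{ct^2}{m+t}\Big)$.
\item $\displaystyle\P(|M-m_*|\ge t)\le4\exp\Big(-\frac{ct^2}{m_*+t}\Big)$.
\item For a subspace property, $m_*$ in the last exponent may be replaced by $\min(m_*,n+1-m_*)$.
\end{enumerate}
\end{theorem}
\begin{proof}
Take $Y$ empty in (\ref{eq:induction}). By Markov's inequality, the product in part 1 is at most $\exp(C_0\lambda^2m-\lambda t)$. Choose $\lambda=c't/(m+t)$ with $c'=\min(\lambda_0,1/(2C_0))$. This gives part 1 with $c=c'/2$.

Part 2 follows by applying part 1 to the pairs $(m_*,t)$ and $(m_*-\lceil t\rceil,\lceil t\rceil)$. The lower tail is empty if $t>m_*$.

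For part 3, consider the dual family $\cA^*=\{V:V^\perp\notin\cA\}$. It is also a subspace property. Since $V_m^\perp$ has the law of $V_{n-m}$,
\begin{equation}
p^*_m=1-p_{n-m}. \label{eq:dual}
\end{equation}
Thus $M^*$ has the law of $n+1-M$, and part 2 applies to it as well.
\end{proof}

In the linear regime, part 1 reads as follows. It holds for any sequence of penalties and signal sets, and any fixed $0<\epsilon<\alpha$.

\medskip
\noindent\underline{\textbf{Zero-one law for recovery:}}
\begin{center}
\fbox{\parbox{0.9\textwidth}{
If (\ref{eq:opt}) fails for some $x\in X$ with probability $e^{-o(n)}$ at ratio $\alpha$, then it fails for some $x\in X$ with overwhelming probability at ratio $\alpha-\epsilon$.

\smallskip
If (\ref{eq:opt}) recovers all of $X$ with probability $e^{-o(n)}$ at ratio $\alpha$, then it recovers all of $X$ with overwhelming probability at ratio $\alpha+\epsilon$.}}
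\end{center}

The first statement is a general way to prove converses of the kind given in \cite{Sto13}: any subexponential lower bound on the failure probability suffices. The law covers the strong and sectional thresholds of $\ell_1$-optimization, all thresholds of $\ell_q$-optimization with $0<q<1$, and their block-sparse and low-rank analogues.

Since blends have nonnegative coefficients, the theorem also applies to inequalities.

\begin{corollary}[Perceptrons with arbitrary weights]
Let $S\subset\R^n$ be a nonempty Borel set and let $\kappa\ge0$. Let $M$ be the least $m$ for which no $w\in S$ satisfies $\langle g_i,w\rangle\ge\kappa$ for all $i\le m$. If $M$ is finite with positive probability, then parts 1 and 2 of Theorem \ref{thm:main} hold. In particular, for the Ising perceptron $S=\{\pm n^{-1/2}\}^n$,
\[
\P(|M-m_*|\ge t)\le4\exp\Big(-\frac{ct^2}{n+t}\Big)\qquad\mbox{and}\qquad\Var M\le Cn .
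\]
\end{corollary}
\begin{proof}
Use part 3 of Theorem \ref{thm:examples}. In the Ising case a union bound gives $\P(M>m)\le2^{n-m}$, so $m_*\le n+2$.
\end{proof}

\section{Upper-bounding the width -- subspace properties}
\label{sec:subspace}

We now determine the optimal constant for subspace properties. Let $\varphi$ and $\Phi$ be the standard normal density and distribution function, and let $I=\varphi\circ\Phi^{-1}$. This function is concave on $[0,1]$, is symmetric about $1/2$, vanishes at the endpoints, and satisfies $I''=-1/I$. Put
\[
\sigma_m=\sqrt{2m(n-m)/n},\qquad\Delta=p_m-p_{m-1}.
\]
Our goal is the inequality
\begin{equation}
\sigma_m\Delta\ge I(p_m)-o(1)\qquad\mbox{as }\min(m,n-m)\to\infty, \label{eq:goal}
\end{equation}
uniformly over all subspace properties $\cA$.

We may assume that $\sigma_m\Delta\le1$. Then $\Delta\to0$, so $I(p_{m-1})=I(p_m)+o(1)$. By (\ref{eq:dual}), passing to $\cA^*$ and replacing $m$ by $n+1-m$ keeps $\Delta$ and replaces $I(p_m)$ by $I(p_{m-1})$. It changes $\sigma_m$ by a factor $1+o(1)$. We may therefore assume that
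\begin{equation}
s:=n-m\ge m-1,\qquad\Delta\le C/\sqrt m . \label{eq:wlog}
\end{equation}

We begin with two lemmas that do not involve $\cA$. Norms and inner products of matrices are those of Frobenius.

\begin{lemma}
\label{lem:quad}
For each $\eta\in(0,1)$ there is $c_\eta>0$ such that, in every dimension, every symmetric $B$ with $\|B\|=1$ satisfies
\[
\P\big(g_1^TBg_1-\tr B<-(1-\eta)\big)\ge c_\eta .
\]
\end{lemma}
\begin{proof}
Suppose that the probability tends to zero along a sequence of matrices. Order their eigenvalues by decreasing modulus, pad with zeros, and pass to a subsequence on which the $i$-th eigenvalue converges to $\lambda_i$ for each $i$. By Lindeberg's theorem applied to the small eigenvalues, the forms converge in law to
\[
Y=\sum_{i\ge1}\lambda_i(Z_i^2-1)+\tau Z_0,\qquad\tau^2=2\Big(1-\sum_i\lambda_i^2\Big),
\]
with independent standard normal $Z_i$. If $\tau\ne0$ or some $\lambda_i<0$, then $Y$ is unbounded below. Otherwise its essential infimum is $-\sum\lambda_i\le-\sum\lambda_i^2=-1$. In both cases $\P(Y<-(1-\eta))>0$, which contradicts the portmanteau theorem.
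\end{proof}

\begin{lemma}
\label{lem:haar}
Let $N\ge3$, and let $P$ be a uniformly random orthogonal projection of rank $r\ge1$ in $\R^N$. Let $B$ be symmetric with $\tr B=0$ and $\|B\|=1$.
\begin{enumerate}
\item $\E(\|PBP\|-r/N)_+\le C/\sqrt N$.
\item If $r\le2N/3$ and $F=F(P)$ takes values in $[0,1]$, then
\[
\E[F\tr(BP)]\le\sqrt{\frac{2r(N-r)}{N^3}}\ \Big(I(\E F)+\frac C{\sqrt r}\Big).
\]
\end{enumerate}
\end{lemma}
\begin{proof}
Let $u_1,\dots,u_N$ be a random orthonormal basis. Then $\E(u_1^TBu_1)^2=2/(N(N+2))$. Since $\E\|Bu_1\|_2^2=1/N$, we also have $\E(u_1^TBu_2)^2=1/((N-1)(N+2))$. With $\xi=\|PB(\Id-P)\|$, it follows that
\[
\E\|PBP\|^2\le\frac{r(r+1)}{N^2},\qquad\mu:=\E\xi^2=\frac{r(N-r)}{(N-1)(N+2)}\le\frac{r(N-r)}{N^2}.
\]
Write $P=OP_0O^T$ with $O$ uniform in $SO(N)$. Both $\|PBP\|$ and $\xi$ are $4$-Lipschitz functions of $O$. By Theorem \ref{thm:standard} their variances are at most $C/N$. Part 1 follows.

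For part 2, let $T=\tr(BP)$. Let $\Omega$ range over the matrices $e_ae_b^T-e_be_a^T$ with $a<b$, and let $\partial_\Omega$ denote the derivative at $t=0$ along $P\mapsto e^{t\Omega}Pe^{-t\Omega}$. We have $\sum\Omega^2=-(N-1)\Id$ and $\sum\Omega P\Omega=P-r\,\Id$. Using $\tr B=0$, we get
\[
\sum_\Omega\partial_\Omega^2T=-2NT,\qquad\sum_\Omega(\partial_\Omega T)^2=2\|PB-BP\|^2=4\xi^2 .
\]
Integration by parts gives $\E[T\psi(T)]=(2/N)\,\E[\xi^2\psi'(T)]$. So part 2 of Theorem \ref{thm:standard} applies to $\tilde T=T/\sqrt{2\mu/N}$ with $\Gamma=\xi^2/\mu$. If $\xi'$ is an independent copy of $\xi$, then
\[
\E|\Gamma-1|\le\frac{\E|\xi-\xi'|(\xi+\xi')}\mu\le\frac C{\sqrt{N\mu}}\le\frac C{\sqrt r}.
\]
Let $Z$ be standard normal. For every real $a$,
\[
\E[F\tilde T]\le a\,\E F+\E(\tilde T-a)_+\le a\,\E F+\E(Z-a)_++C/\sqrt r .
\]
The infimum over $a$ of $a\,\E F+\E(Z-a)_+$ is $I(\E F)$.
\end{proof}

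We return to the property $\cA$ and reveal the rows one at a time. Let $F$ be the indicator of $V_m\in\cA$, let $\cF_j$ be generated by $g_1,\dots,g_j$, and let $X_j=\E[F\mid\cF_j]$. For $0\le j<m$ we write $r=m-j$ and
\[
X_{j+1}-X_j=d_j(g_{j+1}).
\]
Here $d_j$ is a function on $\R^n$ determined by $V_j$, with $\gamma$-mean zero and $|d_j|\le1$. For such functions $\|\cdot\|$ is the $L^2(\gamma)$ norm and $\E_g$ is the integral against $\gamma$, both with $V_j$ held fixed. The degree-two Hermite component of $d_j$ is
\[
q_j(g)=g^TB_jg-\tr B_j,\qquad B_j=\tfrac12\,\E_g[d_j(g)(gg^T-\Id)],\qquad\|q_j\|=\sqrt2\,\|B_j\|.
\]
Let $\Pi_j$ be the projection onto $V_j^\perp$. The value $d_j(g)$ depends only on the line through $\Pi_jg$. Hence $d_j$ is even, $B_j=\Pi_jB_j\Pi_j$, and $\tr B_j=0$. Fix $\eta\in(0,1/2)$, and let $C_\eta$ denote constants depending only on $\eta$.

\medskip\noindent\emph{Step 1: each increment is nearly quadratic.} We claim that
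\begin{equation}
\|d_j\|\le r^{-1/2},\qquad\|d_j-q_j\|\le2/r. \label{eq:nearquad}
\end{equation}
This is clear for $r=1$. For $r\ge2$ write $X_{j+2}-X_j=H(g_{j+1},g_{j+2})$, where
\[
H(g,g')=d_j(g)+d_j(g')+w(g,g').
\]
Given $\cF_j$, the function $F$ is symmetric in the remaining $r$ rows. The first- and second-order terms of its Hoeffding decomposition are $d_j$ and $w$. Orthogonality gives $r\|d_j\|^2+\binom r2\|w\|^2\le1/4$. This proves the first bound, and shows that $\|w\|\le1/r$.

Put $h=(g+g')/\sqrt2$ and $h'=(g-g')/\sqrt2$. The two pairs have the same span, so $H(g,g')=H(h,h')$. Taking the conditional expectation given $h$, we find
\[
d_j(h)-2\,\E[d_j(g)\mid h]=\E[w(g,g')\mid h].
\]
The left side multiplies the degree-$k$ Hermite component of $d_j$ by $1-2^{1-k/2}$, which is at least $1/2$ for $k\ge4$. Since $d_j$ is even and centered, $\|d_j-q_j\|\le2\|w\|$. This proves (\ref{eq:nearquad}).

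\medskip\noindent\emph{Step 2: monotonicity bounds the quadratic part.} Let $D_j=X_j-\P(V_{m-1}\in\cA\mid\cF_j)$. Then $D_j\ge0$ and $\E D_j=\Delta$. Any row is at least as useful as no row, so
\begin{equation}
d_j(g)\ge-D_j\qquad\mbox{for all }g. \label{eq:lower}
\end{equation}
By Lemma \ref{lem:quad}, $d_j-q_j\ge(1-\eta)\|B_j\|-D_j$ on a set of measure at least $c_\eta$. With (\ref{eq:nearquad}) this gives $(1-\eta)\|B_j\|\le D_j+C_\eta/r$. Therefore
\begin{equation}
\E\|B_j\|\le\frac\Delta{1-\eta}+\frac{C_\eta}r . \label{eq:Bcrude}
\end{equation}

\medskip\noindent\emph{Step 3: early increments are smaller.} Let $r'=\lceil m^{3/4}\rceil$, let $j'=m-r'$, and take $j\le j'$. By the symmetry of the rows, $d_j(g)=\E[d_{j'}(g)\mid\cF_j]$ for each $g$. Hence $B_j=\E[B_{j'}\mid\cF_j]$. When $B_j\neq0$, write $\hat B=B_j/\|B_j\|$. Then
\[
\|B_j\|=\E\big[\langle\Pi_{j'}\hat B\Pi_{j'},B_{j'}\rangle\mid\cF_j\big]\le\E\big[\|\Pi_{j'}\hat B\Pi_{j'}\|\,\|B_{j'}\|\mid\cF_j\big].
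\]
Given $\cF_j$, the projection $\Pi_{j'}$ is uniform of rank $s+r'$ in the space $V_j^\perp$ of dimension $s+r$. Part 1 of Lemma \ref{lem:haar} and the bound $\|B_{j'}\|\le1/\sqrt{r'}$ give
\[
\E\|B_j\|\le\frac{s+r'}{s+r}\,\E\|B_{j'}\|+\frac C{\sqrt{sr'}} .
\]
Inserting (\ref{eq:Bcrude}) for $j'$ and using (\ref{eq:wlog}), we obtain
\begin{equation}
\E\|B_j\|\le\frac s{s+r}\cdot\frac\Delta{1-\eta}+C_\eta m^{-3/4}\qquad(r\ge r'). \label{eq:Bfine}
\end{equation}

\medskip\noindent\emph{Step 4: a bound in terms of $X_j$.} Condition on $\cF_j$ for any $j<m$, and put $N=s+r$. Let $P$ be the projection onto $V_m\cap V_j^\perp$, and let $u$ be the direction of $\Pi_jg_{j+1}$. Given $P$, the vector $u$ is uniform on the unit sphere of the range of $P$. Also $\|\Pi_jg_{j+1}\|_2^2$ is independent of $u$ and has mean $N$. With $\hat B$ as above,
\[
\E[F\tr(\hat BP)\mid\cF_j]=r\,\E[F\,u^T\hat Bu\mid\cF_j]=\frac rN\,\E_g[d_j(g)\,g^T\hat Bg]=\frac{2r}N\|B_j\|.
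\]
By (\ref{eq:wlog}) we have $r\le2N/3$. Part 2 of Lemma \ref{lem:haar} now gives
\begin{equation}
\|q_j\|\le a_r\Big(I(X_j)+\frac C{\sqrt r}\Big),\qquad a_r:=\sqrt{\frac s{r(s+r)}}\le\frac1{\sqrt r}. \label{eq:level}
\end{equation}

\medskip\noindent\emph{Step 5: summation.} Let $J(x)=I(\eta+(1-2\eta)x)$. This function is smooth on $[0,1]$, and satisfies $J\ge I$, $-J''\le1/J$ and $J\ge J(0)=J(1)=I(\eta)$. Since $X_0=p_m$ and $X_m\in\{0,1\}$,
\begin{equation}
I(p_m)-I(\eta)\le\sum_{r=1}^m\ell_r,\qquad\ell_r:=\E[J(X_j)-J(X_{j+1})]. \label{eq:telescope}
\end{equation}

For $r\le m^{1/4}$ we use a crude bound. By (\ref{eq:lower}), $\|d_j\|^2\le\E_g|d_j|\le2D_j$. Taylor's formula gives $\ell_r\le C_\eta\Delta$, so these terms contribute at most $C_\eta m^{-1/4}$.

For larger $r$ we expand one order further:
\[
\ell_r\le\E\Big[\frac{\|d_j\|^2}{2J(X_j)}+C_\eta\,\E_g|d_j|^3\Big].
\]
Since $|d_j|\le1$, we have $|d_j|^3\le8|q_j|^3+4(d_j-q_j)^2$. Theorem \ref{thm:hyper} and (\ref{eq:nearquad}) then give $\E_g|d_j|^3\le Cr^{-3/2}$. By (\ref{eq:nearquad}) and (\ref{eq:level}),
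\[
\|d_j\|^2\le\|q_j\|^2+4r^{-2}\le a_r\|q_j\|J(X_j)+Cr^{-3/2}.
\]
Consequently
\[
\ell_r\le\frac{a_r}{\sqrt2}\,\E\|B_j\|+C_\eta r^{-3/2}.
\]
The terms $C_\eta r^{-3/2}$ with $r>m^{1/4}$ sum to at most $C_\eta m^{-1/8}$. By (\ref{eq:Bcrude}) and (\ref{eq:wlog}), the range $m^{1/4}<r<r'$ also contributes at most $C_\eta m^{-1/8}$. For $r\ge r'$ we use (\ref{eq:Bfine}), the bound $\sum_ra_r\le2\sqrt m$, and
\[
\sum_{r=1}^m\frac{a_r}{\sqrt2}\cdot\frac s{s+r}\le\frac1{\sqrt2}\int_0^m\frac{s^{3/2}\,dr}{r^{1/2}(s+r)^{3/2}}=\sqrt{\frac{2sm}{s+m}}=\sigma_m .
\]
Altogether, (\ref{eq:telescope}) becomes
\[
I(p_m)\le I(\eta)+\frac{\sigma_m\Delta}{1-\eta}+C_\eta m^{-1/8}.
\]
Letting $m\to\infty$ and then $\eta\to0$ proves (\ref{eq:goal}). We collect the conclusions in a theorem.

\begin{theorem}[Circular cones have the widest transition]
\label{thm:sharp}
The following statements hold uniformly over all subspace properties.
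\begin{enumerate}
\item As $\min(m,n-m)\to\infty$,
\[
p_m-p_{m-1}\ \ge\ \frac{\varphi(\Phi^{-1}(p_m))-o(1)}{\sqrt{2m(n-m)/n}} .
\]
\item Let $\sigma^2=2m_*(n-m_*)/n\to\infty$. For each fixed $x>0$, both $\P(M>m_*+x\sigma)$ and $\P(M<m_*-x\sigma)$ are at most $1-\Phi(x)+o(1)$. Moreover, $\Var M\le(1+o(1))\sigma^2$.
\end{enumerate}
The bounds in part 2 are attained when the property is that $\ker A$ misses a circular cone. In particular, the constant $2$ cannot be lowered in either part.
\end{theorem}
\begin{proof}
Part 1 is (\ref{eq:goal}).

For part 2, note that $\sigma=o(\min(m_*,n-m_*))$. Hence $\sigma_m=(1+o(1))\sigma$ when $m-m_*=O(\sigma)$. Fix $\delta>0$. For such $m$ with $p_m\in[\delta,1-\delta]$, part 1 gives
\[
\Phi^{-1}(p_m)-\Phi^{-1}(p_{m-1})\ge(1-o(1))/\sigma .
\]
Sum this upward from $p_{m_*}\ge1/2$ and downward from $p_{m_*-1}\le1/2$, stopping if $p_m$ leaves $[\delta,1-\delta]$. Taking $\delta<1-\Phi(x)$ gives both tail bounds. By part 3 of Theorem \ref{thm:main}, the variables $(M-m_*)^2/\sigma^2$ are uniformly integrable. The variance bound follows.

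For sharpness, let the property be that $\ker A$ contains no unit vector $w$ with $w_1\ge\sqrt{1-\tau}$, where $n\tau(1-\tau)\to\infty$. Equivalently, the projection of $e_1$ onto $V_m$ has squared length greater than $\tau$. This squared length has the Beta$(m/2,(n-m)/2)$ law. It is asymptotically normal, with mean $m/n$ and variance $2m(n-m)/(n^2(n+2))$. Hence $(M-n\tau)/\sqrt{2n\tau(1-\tau)}$ converges in law to a standard normal variable.
\end{proof}

For the linear regime we obtain the following bound. It holds for every penalty and every signal set for which $m_*/n\to\alpha_*\in(0,1)$.

\medskip
\noindent\underline{\textbf{Universal bound on the transition window:}}
\begin{center}
\fbox{\parbox{0.9\textwidth}{
For fixed $0<\epsilon<1/2$, the probability that (\ref{eq:opt}) recovers all of $X$ rises from $\epsilon$ to $1-\epsilon$ within
\[
\big(2\Phi^{-1}(1-\epsilon)+o(1)\big)\sqrt{2\alpha_*(1-\alpha_*)\,n}
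\]
additional equations.}}
\end{center}

\section{Discussion}
\label{sec:discuss}

Convex duality plays two roles in \cite{Sto13} and the work that followed. It locates the threshold, and it shows that the threshold is sharp. We have shown that sharpness needs only monotonicity and the Gaussian law. For subspace properties, dropping convexity does not even enlarge the worst-case width to first order.

The theorems apply beyond sparse recovery. One example is the $k$-neighborliness of the convex hull of $n$ Gaussian points in $\R^m$. Another is the non-injectivity of the ReLU layer $v\mapsto\max(A^Tv,0)$, studied in \cite{ReLU}. Both depend monotonically on the row space of $A$, so both have sharp thresholds in $m$. A third example is the existence of a common zero of $m$ i.i.d.\ centered Gaussian polynomials on a given Borel set. This is part 2 of Theorem \ref{thm:examples} applied to the set of feature vectors, and the covariance is arbitrary.

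We leave three questions open. The first is to compute $m_*$ for a general nonconvex set. The second is whether circular cones are also extremal for large deviations; Theorem \ref{thm:main} gives exponential decay there, but not the best exponent. The third is whether they are exactly extremal in finite dimension, in the sense that they minimize $p_m$ for a given $p_{m-1}$. That would be a Kruskal--Katona theorem for real Grassmannians, and Theorem \ref{thm:sharp} is its asymptotic form.

\end{document}
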